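\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\Q{{\bf Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\J{{\mathcal J}}
\def\N{{\mathcal N}}
\def\T{{\mathcal T}}
\def\eps{\epsilon}
\def\len{\operatorname{len}}

\title{Universality of the Jancovici--Lebowitz--Manificat law\\
for zeroes of random entire functions,\\
and its breakdown at the exponent $8/7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(z)=\sum_{n\ge0}\xi_nz^n/\sqrt{n!}$ have i.i.d.\ sub-Gaussian
coefficients, possibly discrete, and let $G$ be a generic smooth domain, such
as an off-centre disk. We study the probability that the number of zeroes in
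$rG$ differs from $|rG|/\pi$ by $r^\alpha$. For $\frac12<\alpha<\frac87$ we
compare it with the same probability for Gaussian coefficients, with errors
that do not affect the leading term of its logarithm. In particular the
Jancovici--Lebowitz--Manificat law is universal in this range.

The value $\frac87$ is sharp. For random signs, and for every law with an
atom, a new regime begins there: the probability is
$\exp(-\Theta(r^{(2\alpha+2)/3}))$ for $\frac87<\alpha<2$, which is much larger
than in the Gaussian case.
\end{abstract}

\section{Introduction}
We work with the following functions and domains.
\begin{itemize}
\item {\bf Flat random series:}
\[ f(z)=\sum_{n=0}^\infty \xi_n\frac{z^n}{\sqrt{n!}}, \]
where the $\xi_n$ are independent copies of a complex random variable $\xi$
with $\E\xi=0$, $\E|\xi|^2=1$ and $\E e^{c|\xi|^2}<\infty$ for some $c>0$. No
smoothness or symmetry is assumed. When $\xi$ is standard complex Gaussian we
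write $g$ for the series. This is the planar Gaussian analytic function.

\item {\bf Generic domains:} $G$ is the interior of a smooth Jordan curve
which avoids $0$, and on which $|z|$ has only non-degenerate critical points.
Examples are the disks $D(z_0,1)$ with $|z_0|\ne0,1$. We put $\Omega=rG$ and
let $r\to\infty$. The domain obtained by moving $\partial\Omega$ outwards
through a small signed distance $\tau$ is denoted by $\Omega_\tau$.
\end{itemize}

Let $n_f(\Omega)$ be the number of zeroes of $f$ in $\Omega$, and call
$\Delta_f(\Omega)=n_f(\Omega)-|\Omega|/\pi$ the \emph{charge}. For $g$ and a
disk of radius $r$ with any centre,
\begin{equation}\label{eq:jlm}
\P\big[|\Delta_g|\ge r^\alpha\big]=\exp\big(-r^{\varphi(\alpha)+o(1)}\big),
\qquad
\varphi(\alpha)=\begin{cases}2\alpha-1,&\frac12<\alpha\le1,\\
3\alpha-2,&1\le\alpha\le2,\\ 2\alpha,&\alpha\ge2.\end{cases}
\end{equation}
Jancovici, Lebowitz and Manificat~\cite{JLM} found this law for Coulomb gases,
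and Sodin conjectured it for $g$. Sodin and Tsirelson~\cite{ST} treated
$\alpha=2$. Krishnapur~\cite{K} treated $\alpha>2$ and proved the lower bound
for $1<\alpha<2$. The proof was completed by Nazarov, Sodin and
Volberg~\cite{NSV}. Exact constants at the scale of the area are due to
Nishry~\cite{N} and to Ghosh and Nishry~\cite{GN}.

The proofs of \eqref{eq:jlm} rely on translation invariance, or on explicit
Gaussian densities. For other coefficients one knows the global distribution
of the zeroes \cite{KZ,NNS}, and their local correlations up to polynomially
small errors \cite{TV}. Such errors are far larger than the probabilities in
\eqref{eq:jlm}. A universal large deviation principle is known for the
empirical measure of Kac polynomials whose coefficients have a
density~\cite{BZ}. Recent universality results for typical fluctuations
include a central limit theorem for real zeroes of Weyl polynomials~\cite{AN}
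and the perimeter law for the variance of eigenvalue counts of i.i.d.\
matrices~\cite{CEK}. We answer two questions about the tails.

\begin{enumerate}
\item {\bf Universality.}

{\bf Question:} Does the probability of a large charge depend on the law of
the coefficients?

Real coefficients make the zero set symmetric about $\R$. To compare with $g$
we therefore assume that
\begin{equation}\label{eq:axis}
\E\xi^2=0\qquad\text{or}\qquad \partial G\cap\R=\emptyset .
\end{equation}

\begin{theorem}\label{thm:univ}
Assume \eqref{eq:axis}. Fix $\frac12<\alpha<\frac87$ and write
$\varphi=\varphi(\alpha)$. There is $\eps>0$ with the following property. Let
$(f_1,f_2)$ be $(f,g)$ or $(g,f)$, and let $(\Omega',\Omega'')$ be
$(\Omega_{-1/r},\Omega)$ or $(\Omega,\Omega_{1/r})$. Then for all large $r$
and all real $t$,
\begin{align*}
\P[n_{f_1}(\Omega')\ge t]&\le e^{r^{\varphi-\eps}}\,
\P[n_{f_2}(\Omega'')\ge t-r^{\alpha-\eps}]+e^{-r^{\varphi+\eps}},\\
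\P[n_{f_1}(\Omega'')\le t]&\le e^{r^{\varphi-\eps}}\,
\P[n_{f_2}(\Omega')\le t+r^{\alpha-\eps}]+e^{-r^{\varphi+\eps}}.
\end{align*}
\end{theorem}

The three domains differ in area by $O(1)$, and the other errors are
negligible, by a power of $r$, at the scales of \eqref{eq:jlm}. So the theorem
transfers more than the exponent. If
$\log\P[\pm\Delta_g(\Omega_\tau)\ge\gamma r^\alpha]\sim-I(\gamma)r^\varphi$
for $|\tau|\le1/r$ with a continuous positive function $I$, then the same
formula holds for $\Delta_f(\Omega)$ with the same $I$.

\item {\bf A new regime.}

{\bf Question:} Where does universality end, and what replaces it?

\begin{theorem}\label{thm:new}
Fix $\frac87<\alpha<2$. There are $c,C>0$ such that for all large $r$ the
following hold.
\begin{enumerate}
\item[(i)] If the law of $\xi$ has an atom, then for either sign
\[ \P[\pm\Delta_f(\Omega)\ge r^\alpha]\ge\exp\big(-Cr^{(2\alpha+2)/3}\big). \]
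\item[(ii)] For every law,
$\P[|\Delta_f(\Omega)|\ge r^\alpha]\le\exp\big(-cr^{(2\alpha+2)/3}\big)$.
\item[(iii)] If there are $K,\beta>0$ such that
\begin{equation}\label{eq:holder}
\sup_a\P[|\xi-a|\le\eta]\le K\eta^\beta\quad\text{for all }\eta>0,
\end{equation}
then $\P[|\Delta_f(\Omega)|\ge r^\alpha]\le\exp(-cr^{3\alpha-2}/\log r)$.
\end{enumerate}
\end{theorem}

Condition \eqref{eq:holder} holds for $g$ and for coefficients uniform on the
unit circle. Since $(2\alpha+2)/3<3\alpha-2$ exactly when $\alpha>\frac87$,
Theorem~\ref{thm:univ} cannot be extended beyond $\frac87$, for any generic
domain. For disks we obtain all the exponents.

\begin{corollary}\label{cor}
Let $G$ be a generic disk and assume \eqref{eq:axis}. Then
\[
\frac{\log\log\big(1/\P[|\Delta_f(\Omega)|\ge r^\alpha]\big)}{\log r}\to
\begin{cases}
2\alpha-1,&\frac12<\alpha\le1,\ \text{every law},\\
3\alpha-2,&1\le\alpha<\frac87,\ \text{every law},\\
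(2\alpha+2)/3,&\frac87\le\alpha<2,\ \text{laws with an atom}.
\end{cases}
\]
\end{corollary}
\end{enumerate}

\begin{remark}
We do not find the constant in the last regime, and we do not prove a lower
bound to match Theorem~\ref{thm:new}(iii) for non-Gaussian laws. Disks centred
at $0$ are not generic and are not treated here.
\end{remark}

The main tool is a Lindeberg principle with multiplicative error
(Lemma~\ref{lem:lind}). It compares values of $f$ with Gaussian values at
exponentially fine precision, and needs no Diophantine input. Its hypothesis
is that each term of the series is well predicted by the earlier terms, and we
verify this with a Szeg\H{o}--Kolmogorov predictor (Lemma~\ref{lem:filter}).
The quantities that measure predictability are known as online ridge leverage
scores~\cite{CMP}, and the auxiliary chain in the proof resembles the
self-balancing walk of~\cite{ALS}. Bounding the increment of the argument
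through the regions where $f$ is small follows~\cite{NSV}. Forcing zeroes by
prescribing coefficients follows~\cite{ST,K}. Independence of distant annuli
is also used in~\cite{AN}.

Section~\ref{sec:pits} contains estimates needed for both theorems.
Theorem~\ref{thm:univ} is proved in Section~\ref{sec:univ}, and
Theorem~\ref{thm:new} and Corollary~\ref{cor} in Section~\ref{sec:new}.

\section{Pits and the charge they carry}\label{sec:pits}

\subsection{Where $8/7$ comes from}
This heuristic is not used in the proofs. Inside an annulus of width $\rho$
about the origin, at distance of order $r$, the series is governed by about
$r\rho$ coefficients. If $\xi$ has an atom, they are all equal with
probability $e^{-Cr\rho}$, and this moves the zeroes in the annulus by about
$\rho$. Where $\partial\Omega$ is tangent to a circle about the origin, it
stays in such an annulus for a length $\sqrt{r\rho}$. So a charge
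$Q=\rho\sqrt{r\rho}$ can be created at the cost $r\rho=(rQ)^{2/3}$. The
Gaussian cost is $Q^3/r^2$, and the two are equal when $Q=r^{8/7}$.

\subsection{Notation}
Constants $c,C$ may depend on $\xi$, $G$ and $\alpha$, and $r$ is always
large. Put
\[ e_n(z)=\frac{z^n}{\sqrt{n!}}e^{-|z|^2/2},\qquad
F(z)=f(z)e^{-|z|^2/2}=\sum_n\xi_ne_n(z). \]
Since $|e_n(z)|^2$ is a Poisson probability,
\begin{equation}\label{eq:en}
|e_n(z)|\le e^{-(|z|-\sqrt n)^2/2}.\qquad\text{Also}\quad
\Big|\sum_ne_n(z)\overline{e_n(z')}\Big|=e^{-|z-z'|^2/2}.
\end{equation}
Fix a small $c_0=c_0(G)$ with
$\partial G\subset\{3c_0<|z|<1/(3c_0)\}$, and let
$\A=\{c_0r\le|z|\le r/c_0\}$. Call a series \emph{tame} if
$|\xi_n|\le r^2+n$ for all $n$. This fails with probability at most
$e^{-cr^4}$. It implies $|F|+|\nabla F|\le r^5$ on $\{|z|\le2r/c_0\}$.

Let $\Gamma_\tau=\partial\Omega_\tau$ for $|\tau|\le1/r$, and
$\Gamma=\Gamma_0$. By smoothness, $\Gamma_\tau$ has length at most $C\rho$ in
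any disk of radius $\rho$, and
$\int_{\Gamma_\tau}|\partial_\nu\log|z-a||\,|dz|\le C$ for all $a$. Here $\nu$
is the outer normal. Let $\kappa(t)$ be the distance from $t$ to the finite
set of critical values of $|z|$ on $\Gamma$. By non-degeneracy, for Borel
$\J\subset\R$,
\begin{equation}\label{eq:len}
\len\{z\in\Gamma:|z|\in\J\}\le C\int_\J\sqrt{r/\kappa(t)}\,dt\le C\sqrt{r|\J|}.
\end{equation}
The same holds on $\Gamma_\tau$, whose critical values differ by at most
$1/r$. On $\Gamma_\tau$ define the signed measure
\[ \omega_f=\frac1{2\pi}\partial_\nu\log|F|\,|dz|
-\frac12\sum_{a\in\Gamma_\tau,\ f(a)=0}\delta_a . \]
By the argument principle, its total mass is $\Delta_f(\Omega_\tau)$.

We call $D(z,\rho)$ a \emph{pit} if $|F|\le e^{-\rho^2}$ on it. A disk inside
a pit is a pit. The next lemma is classical (compare \cite[Lemma 9]{NSV}).

\begin{lemma}\label{lem:local}
Let $f$ be tame, $z\in\A$ and $\log r\le\rho\le c_0r$. If $D(z,\rho)$ is not a
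pit, then on $D(z,4\rho)$
\[ \log|F(\cdot)|=\sum_{j=1}^k\log\frac{|\cdot-a_j|}{\rho}+h,\qquad
k+|h|+\rho|\nabla h|\le C\rho^2, \]
where the $a_j$ are the zeroes of $f$ in $D(z,6\rho)$. In particular
$|\omega_f|(D(z,4\rho))\le C\rho^2$.
\end{lemma}
\begin{proof}
The function $\psi(\zeta)=f(z+\rho\zeta)e^{-\rho\zeta\bar z-|z|^2/2}$ is
entire, with modulus $|F(z+\rho\zeta)|e^{\rho^2|\zeta|^2/2}$. So
$\log|\psi|\le C\rho^2$ for $|\zeta|\le20$, and $\log|\psi|\ge-\rho^2$ at some
point of the unit disk. Jensen's formula gives $k\le C\rho^2$. Divide $\psi$
by the monic polynomial with the same zeroes in $|\zeta|<6$. The quotient
satisfies both bounds with other constants, and Harnack's inequality applies
to its logarithm.
\end{proof}

\subsection{Regular series}
Let $\log r\le s\le r^{1/3}$ and $s^4\le H\le r^4$. A \emph{cell} is a disk in
$\A$ of radius $s/4$ centred at a point of $(s/2)\Z^2$. A \emph{ring} is a set
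$\{js\le|z|<(j+1)s\}$, $j\in\Z$. A family of cells is \emph{sparse} if no ring
contains more than $r/s^3$ of their centres. A series is
$(s,H)$-\emph{regular} if it is tame and every sparse family of cells which
are all pits has fewer than $H/s^4$ members.

\begin{lemma}\label{lem:reg}
$f$ is $(s,H)$-regular with probability at least $1-e^{-cH}$.
\end{lemma}

\begin{lemma}\label{lem:charge}
Let $f$ be $(s,H)$-regular, and suppose that
\[ q_0:=Hs^{-2}\log r+H^{3/2}/r\le r^2/\log r. \]
Then the following hold for all $|\tau|\le1/r$.
\begin{enumerate}
\item[(a)] $f$ has at most $Cr^2$ zeroes within distance $1$ of $\Gamma$.
\item[(b)] The set $\mathcal P=\{z\in\Gamma_\tau:D(z,s)\text{ is a pit}\}$ is
covered by $Cq_0/s^2$ disks of radius $s$.
\item[(c)] If $U\subset\Gamma_\tau$ is covered by $m$ disks of radius $s$,
then $|\omega_f|(U)\le C(q_0+ms^2)$.
\end{enumerate}
\end{lemma}

\begin{remark}\label{rem:holder}
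The proofs show the following as well. Under \eqref{eq:holder}, both lemmas
hold for all $\log r\le s\le r/\log r$ if the word ``sparse'' is deleted from
the definition of regularity and the term $H^{3/2}/r$ is deleted from $q_0$.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:charge}]
Consider $m\ge1$ disjoint pits of radius $\rho\in[s,c_0r]$ with centres
$z_i\in\Gamma_\tau$. We claim that
\begin{equation}\label{eq:mrho}
m\rho^2\le CH/s^2+C\rho\sqrt H\,{\bf 1}_{\{\rho\le CH/r\}} .
\end{equation}
These pits contain at least $cm\rho^2/s^2$ cells. Call a ring full if it
contains more than $r/s^3$ of their centres. Keeping $\lfloor r/s^3\rfloor$
cells from each full ring, and all cells from the other rings, gives a sparse
family. Hence the other rings hold fewer than $H/s^4$ cells, and there are at
most $2H/(rs)$ full rings. If the other rings hold at least half of the cells,
then $m\rho^2\le CH/s^2$. This is the only case under
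Remark~\ref{rem:holder}.

Otherwise the pits have area at least $cm\rho^2$ in a set $\{|z|\in\J\}$ with
$|\J|\le6H/r$. A circle about $0$ meets a pit in length at most $C\rho$, so
\[ m\rho^2\le C\rho\sum_i\big|\J\cap[|z_i|-\rho,|z_i|+\rho]\big| . \]
Bounding each term by $|\J|$ gives $\rho\le CH/r$. The curve has length at
least $\rho$ in each pit, so by Fubini's theorem and \eqref{eq:len} the right
side is also at most
\[ C\int_{\Gamma_\tau}\big|\J\cap[|z|-2\rho,|z|+2\rho]\big|\,|dz|
\le C\rho\sqrt{r|\J|}\le C\rho\sqrt H . \]
This proves \eqref{eq:mrho}.

The right side of \eqref{eq:mrho} is at most $Cq_0=o(r^2)$. So no pit centred
on $\Gamma_\tau$ has radius $c_0r/2$ or more, and Lemma~\ref{lem:local} gives
(a). Also, each $z\in\mathcal P$ has a radius $\rho=2^ks\le c_0r/2$ such that
$D(z,\rho)$ is a pit and $D(z,2\rho)$ is not. Among the points with a given
$\rho$ choose a maximal $2\rho$-separated set, of size $m_\rho$. The
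corresponding disks $D(z,2\rho)$ cover $\mathcal P$. Summing \eqref{eq:mrho}
over dyadic $\rho$ gives $\sum m_\rho\rho^2\le Cq_0$. This proves (b), and
with Lemma~\ref{lem:local} it gives $|\omega_f|(\mathcal P)\le Cq_0$. For (c),
apply Lemma~\ref{lem:local} with $\rho=s$ at one point of
$U\setminus\mathcal P$ in each disk that contains such a point.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Fix a sparse family of $k$ cells. We show that $f$ is tame and all these cells
are pits with probability at most $Ce^{-cks^4}$. There are at most $(Cr^2)^k$
families and $s\ge\log r$, so taking $k=\lceil H/s^4\rceil$ proves the lemma.

Let $\Lambda$ be the set of points of $3\Z^2$ in the cells, so that
$|\Lambda|\asymp ks^2$. Let $N=\lceil4r^2/c_0^2\rceil$,
$V=(e_n(z))_{z\in\Lambda,\,n\le N}$, $\sigma=e^{-s^2/32}$ and
$M=I+\sigma^{-2}V^*V$. By \eqref{eq:en} and diagonal dominance,
$VV^*\ge\frac12I$. Hence $\det M\ge e^{cks^4}$. Write
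$\vec\xi=(\xi_0,\dots,\xi_N)$. On our event $|V\vec\xi\,|\le\sigma$. By the
Cholesky factorization of $M$, this gives
\begin{equation}\label{eq:chol}
\sum_{n\le N}\big(d_n|\xi_n+y_n|^2-|\xi_n|^2\big)
=\vec\xi^{\,*}M\vec\xi-|\vec\xi\,|^2\le1 .
\end{equation}
Here $y_n$ depends only on $\xi_{n+1},\dots,\xi_N$, $\prod d_n=\det M$, and
\[ d_n=\min\{x^*Mx:\ x_n=1,\ x_j=0\text{ for }j>n\}\ge1 . \]
The family is sparse, so Lemma~\ref{lem:filter} below applies with $S=s$ and
$m\le Cr/s^3$. Taking $x_{n-j}=-c_j$ shows that $d_n\le C$.

We claim that for a small fixed $\lambda>0$, all $y$ and all $1\le d\le C$,
\begin{equation}\label{eq:step}
\E\exp\big(-\lambda(d|\xi+y|^2-|\xi|^2)\big)\le d^{-c}.
\end{equation}
Indeed, for $d\le2$ expand the square. By Cauchy--Schwarz and the
sub-Gaussian bound for the centred variable $\xi$, the square of the left side
is at most
\[ \E e^{-2\lambda(d-1)|\xi|^2}\cdot e^{C\lambda^2|y|^2-2\lambda|y|^2}
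\le e^{-c(d-1)}. \]
The left side of \eqref{eq:step} decreases in $d$, so the claim follows. Under
\eqref{eq:holder}, Cauchy--Schwarz also bounds it by $Cd^{-c}$ for large $d$.
Then \eqref{eq:step} holds for all $d\ge1$, and sparseness is not needed.

Integrating over $\xi_0,\xi_1,\dots$ in this order and using Markov's
inequality, we find that \eqref{eq:chol} has probability at most
$e^\lambda(\det M)^{-c}$.
\end{proof}

It remains to construct the predictor.

\begin{lemma}\label{lem:filter}
Let $\log r\le S\le r^{1/3}$, $n\le Cr^2$ and $\Lambda\subset\A$. Suppose that
$\Lambda\cap\{||z|-\sqrt n|\le20S\}$ is covered by $m\le Cr/S^3$ disks of
radius $S$. Then there are real numbers $c_j$, $1\le j\le n$, such that
\[ \sum_jc_j^2\le C'\frac{mS^3}r,\qquad
\Big|e_n-\sum_jc_je_{n-j}\Big|\le e^{-5S^2}\ \text{ on }\Lambda . \]
\end{lemma}
\begin{proof}
If $\sqrt n\le c_0r/2$, take all $c_j=0$. Otherwise put $t=20S/\sqrt n$ and
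$\zeta=\sqrt n/z$. Let $\Lambda'$ be the part of $\Lambda$ on which
$|\log|\zeta||\le t/2$. Let $\mathcal E$ be the set of angles within $t$ of
$\pm\arg z$ for some $z\in\Lambda'$. Then $|\mathcal E|\le CmS/r$.

In the disk $|\zeta|<e^t$, let $h$ be the harmonic measure of
$\{e^{t+i\theta}:\theta\in\mathcal E\}$, and let $\tilde h$ be its conjugate
with $\tilde h(0)=0$. For $z\in\Lambda'$ the point $\zeta$ is within
$(\frac32+o(1))t$ of the midpoint of a boundary arc of this set of length
about $2t$. Hence $h(\zeta)\ge\frac14$. Define
\[ p(\zeta)=\exp\big(-24S^2(h+i\tilde h-h(0))\big)=1+\sum_{j\ge1}p_j\zeta^j . \]
The $p_j$ are real by symmetry. We have $|p|\le e^b$ with
$b=24S^2h(0)\le CmS^3/r\le C$, and $|p(\zeta)|\le Ce^{-6S^2}$ for
$z\in\Lambda'$. By Parseval's identity,
$\sum_{j\ge1}p_j^2e^{2tj}\le e^{2b}-1\le Cb$.

Let $\ell=\lfloor nt/2\rfloor$. Put $c_j=-p_j\sqrt{n^j(n-j)!/n!}$ for
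$j\le\ell$, and $c_j=0$ otherwise. For $j\le\ell$ we have
$n^j(n-j)!/n!\le e^{j^2/n}\le e^{tj}$, so $\sum c_j^2\le Cb$. Moreover
\[ e_n(z)-\sum_jc_je_{n-j}(z)=e_n(z)\Big(p(\zeta)-\sum_{j>\ell}p_j\zeta^j\Big)
\quad\text{on }\Lambda' . \]
There the last sum is at most $C\sum_{j>\ell}e^{-tj/2}\le Cre^{-100S^2}$, and
the required bound follows. For $z\in\Lambda\setminus\Lambda'$ we have
$||z|-\sqrt n|\ge(10-o(1))S$, while $\sqrt n-\sqrt{n-\ell}\le(5+o(1))S$. By
\eqref{eq:en}, $|e_{n-j}(z)|\le e^{-8S^2}$ for $0\le j\le\ell$, which
suffices.
\end{proof}

\section{Universality -- the range $\frac12<\alpha<\frac87$}\label{sec:univ}

\subsection{Proof of Theorem~\ref{thm:univ}}
We use the following comparison, which is proved in the next subsection. Let
$\mu$ be a centred sub-Gaussian law on $\R^k$, $k\le2$, with identity
covariance. Let $v_1,\dots,v_N$ be real $d\times k$ matrices, $N\ge3$, and let
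$\sigma>0$. Put
\[ \Sigma_n=\sigma^2I+\sum_{j\le n}v_jv_j^T,\qquad D_n=v_n^T\Sigma_n^{-1}v_n, \]
\[ \delta_n=\operatorname{tr}D_n,\qquad\delta=\max_n\delta_n,\qquad
\Theta=\sum_n\delta_n^2 . \]

\begin{lemma}\label{lem:lind}
Let $X=\sigma Z+\sum v_n\zeta_n$, where $Z$ is standard Gaussian in $\R^d$,
the $\zeta_n$ have law $\mu$, and all are independent. Let $Y$ be centred
Gaussian with covariance $\Sigma_N$. There are $c,C>0$, depending only on
$\mu$, with the following property. Let $B\ge\log N$ and $B'=B\log N$, suppose
that $\delta B'\le c$, and put
\[ E=C\big(\Theta+\sqrt{\Theta B'}+B'\sqrt{\delta B'}\big). \]
Then for every Borel set $A\subset\R^d$,
\[ \P[X\in A]\le e^E\big(\P[Y\in A]+e^{-B}\big),\qquad
\P[Y\in A]\le e^E\big(\P[X\in A]+e^{-B}\big). \]
\end{lemma}

\noindent{\bf Parameters.} Let $\eps>0$ be small in terms of $\alpha$, and set
\begin{gather*}
w=r^{\max(\alpha-1,0)},\qquad s=wr^{2\eps},\qquad S=wr^{3\eps},\qquad
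\sigma=e^{-S^2},\\
q=r^{\alpha-\eps},\qquad H=r^{\varphi+2\eps},\qquad\lambda=(q/rs)^2 .
\end{gather*}
``Regular'' now means $(s,H)$-regular. We have $q_0\le q$ in
Lemma~\ref{lem:charge}, because $Hs^{-2}\le r^{\alpha-2\eps}$ and because
$\frac32\varphi-1<\alpha$ for $\alpha<\frac87$.

Let $I$ be the set of values $t$ of $|z|$ on $\Gamma$ with
$\kappa(t)\ge\lambda r$. Note that $\lambda r\gg S$. We split $I$ into groups
$I_1,\dots,I_p$, and choose a number $B$ and an integer $J$.
\begin{itemize}
\item If $\alpha<1$, take $p=1$, $I_1=I$, $J=1$ and $B=H$.
\item If $\alpha\ge1$, so that $\lambda=r^{-6\eps}$, put $L=Sr^{6\eps}$. Remove
from $I$ the intervals $[jL,jL+7S]$, $j\in\Z$, and let the $I_i$ be the
components of what remains. Then $p\le Cr/L$. Take
$J=\lceil r^{1-6\eps}/L\rceil$ and $B=w^4r^{17\eps}$.
\end{itemize}
In both cases $JB\ge H$. For $\T\subset\{1,\dots,p\}$ with $|\T|<J$, let
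\[ U_\T=\{z\in\Gamma_\tau:\ [|z|-1,|z|+1]\not\subset I_i
\text{ for all }i\notin\T\}. \]
This set is covered by $Cq/s^2$ disks of radius $s$. Indeed, by \eqref{eq:len}
its $s$-neighbourhood in the curve has length at most $Cq/s$. The radii near
critical values contribute $Cr\sqrt\lambda=Cq/s$. For $\alpha\ge1$ the removed
intervals and the groups in $\T$ contribute at most
$C\lambda^{-1/2}(rS/L+|\T|L)\le Cr^{1-3\eps}=Cq/s$.

\medskip\noindent{\bf Step 1: comparison in one group.} Let $\N_i$ be the set
of points $z\in\sigma\Z^2$ within distance $1$ of $\Gamma$ with $|z|\in I_i$.
Then $|\N_i|\le Cr\sigma^{-2}$. Let
$W_i=\{n:\operatorname{dist}(\sqrt n,I_i)\le3S\}$. These sets are disjoint.
Define independent random vectors
\[ X_i^f=\Big(\sigma Z_z+\sum_{n\in W_i}\xi_ne_n(z)\Big)_{z\in\N_i}, \]
where the $Z_z$ are independent standard Gaussian vectors in
$\R^2=\mathbb C$. Define $X_i^g$ in the same way.

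Write $\xi_n=\iota\zeta_n$, where $\iota:\R^k\to\mathbb C$ is real linear and
$\zeta_n$ has identity covariance. Then $X_i^f$ has the form in
Lemma~\ref{lem:lind}, with $v_nx=(e_n(z)\,\iota x)_{z\in\N_i}$ and the indices
in increasing order. For any vectors $y$ and $x_j$,
\[ y^T\Sigma_n^{-1}y\le y^T\Sigma_{n-1}^{-1}y\le
\sum_{j<n}|x_j|^2+\sigma^{-2}\Big|y-\sum_{j<n}v_jx_j\Big|^2 . \]
By \eqref{eq:len}, Lemma~\ref{lem:filter} applies to $\N_i$ and $n\in W_i$
with $m\le C\sqrt{r/\kappa(\sqrt n)}$. Terms of the predictor with index
outside $W_i$ can be dropped, since they have $|e_{n-j}|\le e^{-9S^2/2}$ on
$\N_i$. The prediction error is then at most $e^{-4S^2}$. Taking $y=v_nx$ and
$x_{n-j}=c_jx$, we get
\begin{equation}\label{eq:lev}
\delta_n\le CS^3\big(r\kappa(\sqrt n)\big)^{-1/2}.
\end{equation}

If $\alpha<1$, this gives $\delta\le r^{-\alpha+O(\eps)}$ and
$\Theta\le CS^6\log r$. Hence $\delta B'\le r^{\alpha-1+O(\eps)}$ and
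\[ E\le r^{O(\eps)}\big(r^{\varphi/2}+r^{\varphi-(1-\alpha)/2}\big). \]
If $\alpha\ge1$, then $\delta\le w^3r^{-1+O(\eps)}$ and $|W_i|\le CrL$. Hence
$\Theta$ and $\delta B'$ are both at most
$w^7r^{-1+O(\eps)}=r^{7\alpha-8+O(\eps)}$. Using $rw^3=r^\varphi$, we get
\[ E\le w^4r^{(7\alpha-8)/2+O(\eps)},\qquad
pE\le r^{\varphi+(7\alpha-8)/2+O(\eps)} . \]
In both cases Lemma~\ref{lem:lind} applies for small $\eps$, with a common $E$
satisfying $p(E+3)\le r^{\varphi-2\eps}$.

If $\E\xi^2=0$, the Gaussian vector $Y$ of the lemma has the law of $X_i^g$.
Otherwise their covariances differ only through the numbers
$\E\xi^2\sum_{n\in W_i}e_n(z)e_n(z')$. By \eqref{eq:axis} and \eqref{eq:en},
these have modulus at most
$e^{-|z-\bar z'|^2/2}+r^Ce^{-9S^2}\le r^Ce^{-9S^2}$. Both covariance matrices
are at least $\sigma^2I$, so their relative difference has operator norm at
most $e^{-4S^2}$. The dimension is at most $Cre^{2S^2}$. Thus the logarithms
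of the two densities differ by at most $1$ wherever the standardized vector
has squared norm at most $e^{3S^2}$, and this fails with probability less than
$e^{-B}$. We conclude that for all Borel $A$,
\begin{equation}\label{eq:group}
\P[X_i^{f_1}\in A]\le e^{E+2}\big(\P[X_i^{f_2}\in A]+e^{-B}\big).
\end{equation}

\medskip\noindent{\bf Step 2: all groups together.} By \eqref{eq:group} and
the Hahn decomposition, the law of $X_i^{f_1}$ is at most $e^{E+2}$ times the
sum of the law of $X_i^{f_2}$ and a measure of mass $e^{-B}$. Multiply these
bounds and expand the product. Let $X=(X_i)_{i\le p}$, and let $\pi_\T$ be the
projection that forgets the groups in $\T$. For every open set $A$ we obtain
\begin{equation}\label{eq:prod}
\P[X^{f_1}\in A]\le2^pe^{p(E+2)}
\Big(\max_{|\T|<J}\P[\pi_\T X^{f_2}\in\pi_\T A]+e^{-JB}\Big).
\end{equation}

\medskip\noindent{\bf Step 3: the observations determine the charge.} Let
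$\psi_1,\psi_2$ be deterministic regular series, and put
$\Psi_j=\psi_je^{-|z|^2/2}$. Suppose that $|\T|<J$ and
$|\Psi_1-\Psi_2|\le2r^3\sigma$ on $\N_i$ for all $i\notin\T$. We claim that
\begin{equation}\label{eq:stab}
n_{\psi_1}(\Omega')\le n_{\psi_2}(\Omega'')+Cq,\qquad
n_{\psi_2}(\Omega')\le n_{\psi_1}(\Omega'')+Cq .
\end{equation}
By Lemma~\ref{lem:charge}(a), we can choose $\tau$ so that
$\Omega'\subset\Omega_\tau\subset\Omega''$ and all zeroes of $\psi_1$ are at
distance at least $r^{-4}$ from $\Gamma_\tau$. Let $U=U_\T\cup\mathcal P$,
where $\mathcal P$ is the set in Lemma~\ref{lem:charge}(b) for $\psi_1$. It is
covered by $Cq/s^2$ disks of radius $s$. By Lemma~\ref{lem:charge}(c),
$|\omega_{\psi_j}|(U)\le Cq$ for $j=1,2$.

Now let $z\in\Gamma_\tau\setminus U$. On $D(z,r^{-4}/2)$,
Lemma~\ref{lem:local} gives $|\Psi_1|\ge e^{-Cs^2\log r}$. The gradient bound
for tame series gives $|\Psi_1-\Psi_2|\le e^{-S^2/2}$ on the same disk. Since
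$S^2=s^2r^{2\eps}$, we have $|\psi_2/\psi_1-1|\le e^{-S^2/3}$ there. By
Cauchy's estimate, $|\nabla\log|\psi_2/\psi_1||\le1/r$ at $z$. So
$\omega_{\psi_1}$ and $\omega_{\psi_2}$ differ by $O(1)$ on
$\Gamma_\tau\setminus U$. Hence
$|n_{\psi_1}(\Omega_\tau)-n_{\psi_2}(\Omega_\tau)|\le Cq$, and \eqref{eq:stab}
follows.

\medskip\noindent{\bf Step 4: conclusion.} Call a sample good if the series is
regular and $|Z_z|\le r^2$ for all $z$. By Lemma~\ref{lem:reg} and a union
bound, this fails with probability at most $2e^{-cH}$. For a good sample,
\eqref{eq:en} shows that each coordinate of $X^f$ is within $r^3\sigma$ of the
corresponding value of $F$, with strict inequality. The same holds for $g$.

Let $A$ be the open set of vectors $x$ for which some regular series $\psi_1$
has $n_{\psi_1}(\Omega')\ge t$ and $\max_z|x_z-\Psi_1(z)|<r^3\sigma$. Then
\[ \P[n_{f_1}(\Omega')\ge t]\le\P[X^{f_1}\in A]+2e^{-cH}. \]
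By \eqref{eq:stab}, for $|\T|<J$,
\[ \P[\pi_\T X^{f_2}\in\pi_\T A]\le\P[n_{f_2}(\Omega'')\ge t-Cq]+2e^{-cH}. \]
Insert these in \eqref{eq:prod}. Since $p(E+3)\le r^{\varphi-2\eps}$ and
$JB\ge H=r^{\varphi+2\eps}$, we get the first inequality of the theorem with
$\eps/2$ in place of $\eps$. The second follows in the same way, with the
condition $n_{\psi_1}(\Omega'')\le t$ in the definition of $A$. \qed

\subsection{Proof of Lemma~\ref{lem:lind}}
{\bf A change of measure.} Let $T_n=\sigma Z+\sum_{j\le n}v_j\zeta_j$ and
$u_n=v_n^T\Sigma_n^{-1}T_n$. Let $\gamma_n$ be the centred Gaussian density
with covariance $\Sigma_n$. If the $\zeta_j$ were Gaussian, then given $T_n$
the vector $\zeta_n$ would be Gaussian with mean $u_n$ and covariance $I-D_n$.
By Bayes' formula, therefore,
\[ \frac{\gamma_{n-1}(T_n-v_nx)}{\gamma_n(T_n)}=\mathcal L(x;u_n,D_n), \]
where
\[ \mathcal L(x;u,D)=\det(I-D)^{-1/2}
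\exp\Big(\tfrac12|x|^2-\tfrac12(x-u)^T(I-D)^{-1}(x-u)\Big). \]
Put $K_n=\int\mathcal L(x;u_n,D_n)\,\mu(dx)$ and $R_j=\sum_{n>j}\log K_n$.

Let $\P_j$ be the law under which $\zeta_1,\dots,\zeta_j$ are standard
Gaussian and the other $\zeta_n$ have law $\mu$. Let $\Q$ be the law of the
following backward chain. Draw $T_N$ from $\gamma_N$. Given $T_n$, draw
$\zeta_n$ from $K_n^{-1}\mathcal L(x;u_n,D_n)\mu(dx)$, and put
$T_{n-1}=T_n-v_n\zeta_n$. The product of the factors $\mathcal L$ telescopes,
so
\begin{equation}\label{eq:com}
d\Q=e^{-R_j}\,d\P_j\quad\text{on the $\sigma$-field generated by }
T_N,\zeta_N,\dots,\zeta_{j+1}.
\end{equation}
We show below that
\begin{equation}\label{eq:Rsmall}
\P_j[|R_i|>E]\le e^{-2B}\quad\text{for all }i,j .
\end{equation}
The first inequality of the lemma follows at once from \eqref{eq:com} with
$j=0$. For the second, note that $R_N=0$, and that $R_{j-1}$ is measurable for
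the $\sigma$-field in \eqref{eq:com}. Hence
\[ \Q[R_0<-E]\le\sum_{j=1}^N\Q[R_j\ge-E>R_{j-1}]
\le e^E\sum_{j=1}^N\P_j[R_{j-1}<-E]\le e^{E-B}. \]
Also $\Q[T_N\in A,\ R_0\ge-E]\le e^E\P[X\in A]$, and $T_N$ has the law of $Y$
under $\Q$.

\medskip\noindent{\bf Expansion of $K_n$.} Give $u$ weight $1$ and $D$ weight
$2$. In the Taylor expansion of $\mathcal L$ at $(u,D)=0$, the terms of weight
$l$ are polynomials in $x$ of degree at most $l$. The Gaussian integral of
$\mathcal L$ is identically $1$, and $\mu$ has the Gaussian moments up to
order two. So the terms of weights $1$ and $2$ integrate to zero. For
$|u|\le1$ and $0\le D\le\frac12I$, the derivatives of $\mathcal L$ are bounded
by a polynomial in $|x|$ times $e^{2|x|}$. Thus, when $|u_n|$ is less than a
small constant,
\begin{equation}\label{eq:taylor}
\log K_n=\chi(u_n)+\langle b_n,u_n\rangle+O(|u_n|^4+\delta_n^2).
\end{equation}
Here $\chi$ is a fixed cubic form, and the $b_n$ are deterministic with
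$|b_n|\le C\delta_n$.

\medskip\noindent{\bf Covariances.} From now on fix any $\P_j$. For $m\le n$,
\[ \mathcal C_{nm}:=\E u_nu_m^T=v_n^T\Sigma_n^{-1}v_m=\E u_n\zeta_m^T, \]
while $\E\zeta_nu_m^T=0$ for $m<n$. So the vectors $\zeta_n-u_n$ are
uncorrelated, with covariances $I-D_n\le I$. It follows that the linear map
$(Z,\zeta)\mapsto(u_n)_n$ has norm at most $2$, and that
$\mathcal C^2\le4\mathcal C$. In Hilbert--Schmidt norms,
$\sum_m\|\mathcal C_{nm}\|^2\le4\delta_n$ and
$\|\mathcal C_{nm}\|\le\frac12(\delta_n+\delta_m)$. Third moments of
independent centred vectors add, so
\begin{equation}\label{eq:mean}
\sum_n|\E\chi(u_n)|\le C\sum_{n,m}\|\mathcal C_{nm}\|^3\le C\Theta .
\end{equation}

\medskip\noindent{\bf Concentration.} If $\Phi$ is a convex $1$-Lipschitz
function of $(Z,\zeta)$, then
\begin{equation}\label{eq:conc}
\P_j\big[|\Phi-\E\Phi|>C\sqrt{b\log N}\big]\le e^{-b}\qquad(b\ge1).
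\end{equation}
To see this, truncate the $\zeta_n$ at $C\sqrt{\log N}$. The discarded part
$\zeta''$ satisfies $\E e^{c|\zeta''|^2}\le(1+1/N)^N$. Then apply Gaussian
concentration in $Z$, and Talagrand's inequality~\cite{Tal} in the truncated
variables. The latter says that a convex $1$-Lipschitz function of independent
vectors of norm at most $a$ has sub-Gaussian fluctuations on the scale $Ca$.

Each $u_n$ is sub-Gaussian on the scale $\sqrt{\delta_n}$. Since
$\delta B'\le c$, \eqref{eq:taylor} applies to all $n$ with probability at
least $1-e^{-5B}$. The sum $\sum_{n>i}\langle b_n,u_n\rangle$ is a linear
function of norm at most $C\sqrt\Theta$, so it exceeds $C\sqrt{\Theta B}$ in
modulus with probability at most $e^{-5B}$. The seminorm
$(\sum|u_n|^4)^{1/4}$ has mean at most $C\Theta^{1/4}$ and Lipschitz constant
at most $(4\delta)^{1/4}$. By \eqref{eq:conc}, with probability at least
$1-e^{-b}$,
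\begin{equation}\label{eq:four}
\sum_n|u_n|^4\le V_b:=C(\Theta+\delta b^2\log^2N).
\end{equation}

Finally, $\sum_{n>i}\chi(u_n)$ is a linear combination, with bounded
coefficients, of at most eight convex functions
$\Phi=\sum_{n>i}\langle a,u_n\rangle_+^3$ with $|a|=1$. On the set
\eqref{eq:four} we have $|\nabla\Phi|\le6\sqrt{V_b}$. So on that set $\Phi$
equals a convex $6\sqrt{V_b}$-Lipschitz function, namely the supremum of its
tangent planes at the points of the set. By \eqref{eq:conc}, for every
$b\ge2$, $\Phi$ is within $C\sqrt{V_b\,b\log N}$ of its median with
probability at least $1-2e^{-b}$. Integrating in $b$ lets us replace the
median by the mean. Now take $b=CB$ and combine these bounds with
\eqref{eq:taylor} and \eqref{eq:mean}. Since $\delta B'\le c$, we obtain
\eqref{eq:Rsmall}. \qed

\section{The new regime -- the range $\frac87<\alpha<2$}\label{sec:new}

\begin{proof}[Proof of Theorem~\ref{thm:new}]
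Write $Q=r^\alpha$.

\medskip\noindent{\bf Lower Bound.} Let $a$ be an atom of $\xi$. Put
$R=\max_\Gamma|z|$ and $\rho=A_0(Q^2/r)^{1/3}$, where $A_0$ is a large
constant. Then $r^{3/7}\le\rho=o(r)$. Take $b=1$ to produce an excess of
zeroes and $b=-\frac12$ to produce a deficit, and set
\[ x(z)=\frac{|z|-R}\rho+b,\qquad u(x)=-(1-|x|)_+^2 . \]
Call $n$ frozen if $|x(\sqrt n)|\le1$, and free otherwise. Let $f^*$ be
obtained from $f$ by replacing the frozen coefficients by $a$. It has the law
of $f$ conditioned on an event of probability at least
$e^{-Cr\rho}=e^{-CA_0(rQ)^{2/3}}$. So it suffices to show that
$\pm\Delta_{f^*}(\Omega)\ge Q$ with probability tending to $1$. We may assume
that $f$ is tame.

\emph{The size of $F^*$.} We have
\[ F^*=a\sum_ne_n+\sum_{n\text{ free}}(\xi_n-a)e_n . \]
By Stirling's formula,
$\log|e_n(z)|=-(1+o(1))(|z|-\sqrt n)^2+O(\log r)$ when $z\in\A$ and
$|z|-\sqrt n=O(\rho)$. Also $|e_n(z)|$ is unimodal in $n$. Using
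Lemma~\ref{lem:const} below for the first sum, we get
\begin{equation}\label{eq:up}
\log|F^*|\le\rho^2(u(x)+o(1))
\end{equation}
at all points with $|x|\le5$ whose distance from the positive half-axis is at
least $2\rho$.

Fix a small $\eta>0$. At any point with $|x|\le5$, at least $c_\eta r\rho$
free indices satisfy $\log|e_n|\ge\rho^2(u(x)-\eta)$. We apply the
Kolmogorov--Rogozin inequality~\cite{Rog}. It states that if each of $m$
independent real variables gives mass at most $1-c$ to every interval of
length $l$, then their sum gives mass at most $C/\sqrt m$ to every such
interval. It applies to the real parts or to the imaginary parts of at least
half of these terms. Hence
\begin{equation}\label{eq:down}
\P\big[\log|F^*|<\rho^2(u(x)-2\eta)\big]\le C_\eta(r\rho)^{-1/2}.
\end{equation}

Near each of the finitely many points $Re^{i\theta_j}\in\Gamma$ use the
coordinates $x$ and $y=(\arg z-\theta_j)\sqrt{r/\rho}$. Let $\mathcal R$ be
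the union of the boxes $\{|x|\le4,\ |y|\le C_1\}$, with $C_1$ a large
constant. Its area is of order $\rho^{3/2}r^{1/2}$. Cover it by
$C_\eta\sqrt{r/\rho}$ disks of radius $\eta\rho$ with bounded overlap. With
probability $1-O_\eta(1/\rho)$, the event in \eqref{eq:down} occurs at none of
the centres.

The function $\log|F^*|+|z|^2/2$ is subharmonic. So the mean of $\log|F^*|$
over each disk is at least its value at the centre minus $\eta^2\rho^2$. With
\eqref{eq:up}, this shows that the mean of $|\log|F^*|-\rho^2u|$ over the disk
is at most $C\eta\rho^2$. The exceptions are the disks near the positive
half-axis. They have total area $O(\rho^2)=o(|\mathcal R|)$, and on them the
bound $|F^*|\le r^5$ makes this mean $O(\rho^2)$. As $\eta$ is arbitrary,
\[ \rho^{-2}\log|F^*|\to u(x)\quad\text{in }L^1(dx\,dy)\text{ on each box, in
probability.} \]

\emph{The charge of the caps.} The counting measure of the zeroes is
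$\frac1\pi+\frac1{2\pi}\nabla^2\log|F^*|$. On smooth functions of $(x,y)$, the
operator $\rho^2\nabla^2$ converges to $\partial_x^2$. Divide the counting
measure by the Jacobian $R\rho^{3/2}r^{-1/2}$. It then converges vaguely, in
probability, to
\[ \Big(\frac1\pi+\frac{u''}{2\pi}\Big)dx\,dy
=\frac1\pi\big(1+2\delta_0(x)-{\bf 1}_{|x|<1}\big)\,dx\,dy . \]
The set $\Omega\cap\{x>-2\}$ consists of one cap in each box. The $j$-th cap
converges to a region $\{-2<x<b-k_jy^2\}$ with $k_j>0$, whose boundary is null
for the limit measure. Therefore, in probability,
\[ \frac{\Delta_{f^*}(\Omega\cap\{x>-2\})}{\rho^{3/2}r^{1/2}}\to
c_G\Big(2\sqrt{b_+}-\int_{-1}^1\sqrt{(b-x)_+}\,dx\Big),\qquad c_G>0 . \]
The bracket equals $2-\frac43\sqrt2>0$ for $b=1$, and it is negative for
$b=-\frac12$. Since $\rho^{3/2}r^{1/2}=A_0^{3/2}Q$, for large $A_0$ the caps
carry a charge of the desired sign and of size at least $2Q$.

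\emph{The rest of the domain.} Apply Lemma~\ref{lem:reg} with $s=\log r$ and
$H=s^4$. With probability tending to $1$, no cell is a pit for $f$. On
$\{x\le-\frac32\}$ we have $|F^*-F|\le r^Ce^{-\rho^2/8}$. So no disk of radius
$s$ centred on the boundary of $\Omega\cap\{x\le-2\}$ is a pit for $f^*$. This
boundary lies in the union of $\Gamma$ and the circle $\{x=-2\}$. By
Lemma~\ref{lem:local} and the argument principle, the charge of
$\Omega\cap\{x\le-2\}$ is $O(r\log r)=o(Q)$. This proves (i).

\medskip\noindent{\bf Upper Bound.} The curve $\Gamma$ is covered by $Cr/s$
disks of radius $s$. So Lemma~\ref{lem:charge}(c) gives
$|\Delta_f(\Omega)|\le C(q_0+rs)$ for every $(s,H)$-regular $f$.

For (ii), take $s=r^{1/7}$ and $H=c_1(rQ)^{2/3}$. Since $\alpha>\frac87$, both
$rs$ and $Hs^{-2}\log r$ are $o(Q)$, while $H^{3/2}/r=c_1^{3/2}Q$. For small
$c_1$, regularity thus forces $|\Delta_f(\Omega)|<Q$, and Lemma~\ref{lem:reg}
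gives the bound. For (iii), argue in the same way using
Remark~\ref{rem:holder}, with $s=c_1Q/r$ and $H=c_1Qs^2/\log r$.
\end{proof}

The lower bound used the following estimate for the series with equal
coefficients.

\begin{lemma}\label{lem:const}
For $z\in\A$ and $\vartheta=|\arg z|\le\pi$,
\[ \Big|\sum_ne_n(z)\Big|\le
Cr^2\big(e^{-\vartheta^2|z|^2/2}+e^{-cr^2}\big). \]
\end{lemma}
\begin{proof}
We may assume $\vartheta|z|^2\ge1$, since otherwise \eqref{eq:en} suffices.
Write $z=|z|e^{i\theta}$ with $0<\theta<2\pi$, and write $\zeta!$ for the
Gamma function at $\zeta+1$. Let $t_1,t_2$ be the first half-integers above
$|z|^2/2$ and $2|z|^2$. The terms with $n\notin(t_1,t_2)$ contribute at most
$e^{-cr^2}$. The sum of the others is the integral of
\[ \frac{|z|^\zeta e^{-|z|^2/2}}{\sqrt{\zeta!}}\cdot
\frac{e^{i\theta\zeta}}{e^{2\pi i\zeta}-1} \]
around the rectangle of points $\zeta=t+iv$ with $t_1\le t\le t_2$ and
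$|v|\le\vartheta|z|^2$. On the contour the second factor is at most
$Ce^{-\vartheta|v|}$. Also
\[ |t!/\zeta!|^2=\prod_{k\ge1}\Big(1+\frac{v^2}{(t+k)^2}\Big)\le e^{v^2/t}. \]
So the integrand is at most
$C|z|^te^{-|z|^2/2}(t!)^{-1/2}e^{-\vartheta|v|+v^2/(2|z|^2)}$. By Stirling's
formula, this is at most $Ce^{-\vartheta^2|z|^2/2}$ on the horizontal sides,
and at most $e^{-cr^2}$ on the vertical sides.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The zero set of $g$ is translation invariant, and $\Omega_{\pm1/r}$ are disks
of radii $r\pm1/r$. For $\frac12<\alpha<\frac87$, the upper bound on the
probability follows from Theorem~\ref{thm:univ} and from \eqref{eq:jlm} at
exponents slightly smaller than $\alpha$.

For the lower bound we use the following one-sided estimates for a disk of
radius $r$. The first is the lower bound proved in~\cite{NSV}, and the second
is \cite[Theorem 4]{K}:
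\begin{align*}
\P[\Delta_g\le-cr^\beta]&\ge e^{-Cr^{2\beta-1}}&&(\tfrac12<\beta<1),\\
\P[\Delta_g\ge r^\beta]&\ge e^{-Cr^{3\beta-2}}&&(1<\beta<2).
\end{align*}
Apply Theorem~\ref{thm:univ} with $(f_1,f_2)=(g,f)$, and let $\beta\ne1$
decrease to $\alpha$. For $\alpha>\frac87$ the corollary is
Theorem~\ref{thm:new}(i) and (ii). The case $\alpha=\frac87$ follows by
monotonicity in $\alpha$.
\end{proof}

\end{document}
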